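# The dynamical phase transition and the microscopic shock of ASEP with deterministic initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the local law of the asymmetric simple exclusion process (ASEP) at shocks created by deterministic initial data. Assume only that the data have a macroscopic profile and that finitely many characteristics meet at the shock. Then the law at a deterministic site is asymptotically a mixture of Bernoulli measures, unless the density jumps from 0 to 1. At an ordinary shock, the law seen from a second class particle converges to the stationary shock measure, which we show is unique. For data with a KPZ scaling limit, the weights of the mixture and the $t^{1/3}$ fluctuations of the second class particle are given by independent KPZ fixed points. This extends Nejjar's dynamical phase transition from an iterated limit at one degenerate shock to a single large-time limit at shocks between arbitrary densities in $(0,1)$, including collisions of shocks.

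## 1. Introduction

In ASEP on $\mathbb Z$, particles jump right at rate $p$ and left at rate $q$, where $p>q\ge0$, and jumps to occupied sites are suppressed. We normalise time so that $p-q=1$. Write $\nu_\rho$ for the Bernoulli product measure of density $\rho$, $j(\rho)=\rho(1-\rho)$ for its flux, and $\tau_x\eta=\eta(x+\cdot)$. The *left* and *right densities* of $\eta$ are the limits of its averages over $[-n,0]$ and $[0,n]$.

### 1.1 Previous results

At continuity points of the macroscopic density, ASEP converges locally to a Bernoulli measure (Bahadoran–Mountford [BM]).

At a shock created by *Bernoulli* initial data, the limit is a mixture of Bernoulli measures with Gaussian weights ([ABL, FF], and [FFV] for colliding shocks). For such data, the process seen from a second class particle converges to a stationary shock measure ([FKS, F]; see [DLS] for a formula).

For *deterministic* data and $q>0$, the best results are Nejjar's [N1, N2]. He takes
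$$\eta_0=\mathbf 1_{(-\infty,-b)}+\mathbf 1_{[0,b]},\qquad b=t-2\sqrt{Mt}.$$
Here only the extreme edges of two rarefaction fans touch at time $t$, and the density jumps from 0 to 1. The main theorem of [N2] is
$$\lim_{M\to\infty}\lim_{t\to\infty}\operatorname{Law}(\tau_{\xi M^{1/3}}\eta_t)=(1-P(\xi))\nu_0+P(\xi)\nu_1,\qquad P(\xi)=\mathbb P(\chi-\chi'\le\xi),\tag{1}$$
where $\chi,\chi'$ are independent Tracy–Widom GUE variables. For the same data, [N2] proves convergence of the process seen from the second class particle.

For $q=0$, the $t^{1/3}$ fluctuations of the *position* of the second class particle are known for flat and for block data [FGN, BF, FN2]. Bufetov and Dordzhiev [BD] give an exact one-time formula for this position when $q>0$, and announce work in progress on its asymptotics at shocks. For the KPZ equation, Dunlap and Sorensen [DS] obtain shock fluctuations and show that time-averaged limits are mixtures.

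### 1.2 Results

A *height function* is a map $h:\mathbb Z\to\mathbb Z$ with $h(x-1)-h(x)=\eta(x)\in\{0,1\}$, extended linearly to $\mathbb R$. Let $N\to\infty$ along any sequence of reals. A sequence $h=h^N$ *has profile* $H$ if $h(Ny)/N\to H(y)$ for all $y$ (in probability, if $h$ is random). This convergence is automatically locally uniform. Put
$$G(u)=\max_{0\le\rho\le1}\{j(\rho)-\rho u\},\qquad Q_tH(x)=\min_y\Big\{H(y)+tG\Big(\frac{x-y}t\Big)\Big\}.$$
The function $G$ is convex and $C^1$. It equals $-u$ for $u\le-1$, $(1-u)^2/4$ for $|u|\le1$, and $0$ for $u\ge1$. The expression being minimised is nonincreasing for $y\le x-t$ and nondecreasing for $y\ge x+t$. The macroscopic density is $-\partial_xQ_tH$.

Our standing assumption is the following.

**(H)** The initial configurations $\eta_0=\eta_0^N$ are deterministic. Their heights $h_0$, with $h_0(0)=0$, have profile $H$. For some $x_0$, the function $H(y)+G(x_0-y)$ has exactly $k\ge2$ minimisers $y_1<\dots<y_k$ in $[x_0-1,x_0+1]$.

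Set $v_i=x_0-y_i$ and $\rho_i=(1-v_i)/2$. At time 1 the macroscopic density jumps from $\rho_1$ to $\rho_k$ at $x_0$. The case $k=2$ is an ordinary shock, and $k\ge3$ is a collision of shocks.

Statements about the second class particle also use:

**(S)** $k=2$, $y_1<0<y_2$, $\eta_0(0)=0$, and a second class particle $X_t$ starts at $0$.

Under (S), $\eta_t$ denotes the first class particles, and we write $\rho=\rho_1$, $\lambda=\rho_2$, $v=1-\rho-\lambda$.

**Theorem 1 (dynamical phase transition).** Assume (H) and $(\rho_1,\rho_k)\ne(0,1)$. Let $x_N\in\mathbb Z$ satisfy $x_N/N\to x_0$. Then every limit point of the law of $\tau_{x_N}\eta_N$ is a convex combination of $\nu_{\rho_1},\dots,\nu_{\rho_k}$. Under (S), for every local function $\phi$,
$$\mathbb E\phi(\tau_{x_N}\eta_N)=\mathbb P(X_N>x_N)\,\nu_\rho(\phi)+\mathbb P(X_N\le x_N)\,\nu_\lambda(\phi)+o(1).$$

The pair $(0,1)$ must be excluded, because blocking measures occur there [N2].

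**Theorem 2 (the microscopic shock).** For all $0\le\rho<\lambda\le1$, ASEP seen from a second class particle has exactly one stationary law $\hat\mu_{\rho,\lambda}$ under which the left and right densities are almost surely $\rho$ and $\lambda$. Under (H) and (S),
$$\operatorname{Law}(\tau_{X_N}\eta_N)\longrightarrow\hat\mu_{\rho,\lambda}.$$
In particular, this holds for every fixed initial configuration with left density $\rho$ and right density $\lambda$.

Applied to Bernoulli data, Theorem 2 shows that $\hat\mu_{\rho,\lambda}$ is the shock measure of [FKS, F].

To compute the weights in Theorem 1 we need an assumption on the KPZ scale. Let UC be the space of upper semicontinuous functions $\mathfrak f:\mathbb R\to[-\infty,\infty)$, not identically $-\infty$, with at most linear growth. Local UC convergence means local Hausdorff convergence of hypographs. The KPZ fixed point [MQR] is
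$$\mathfrak h(\mathfrak f;s,w)=\sup_u\{\mathfrak f(u)+\mathcal L(u,0;w,s)\},$$
where $\mathcal L$ is the directed landscape [DOV]. Set
$$\sigma_i=j(\rho_i)^{2/3},\qquad \ell_i=2j(\rho_i)^{1/3},\qquad L_i(t,x)=NH(y_i)+j(\rho_i)t-\rho_i(x-Ny_i).$$

**(K)** We have $0<\rho_1$ and $\rho_k<1$. For each $i$, the functions
$$\mathfrak f_i^N(u)=\frac{L_i(0,x)-h_0(x)}{\sigma_iN^{1/3}},\qquad x=Ny_i+\ell_iuN^{2/3},$$
converge locally in UC to some $\mathfrak f_i\in\mathrm{UC}$. For some $c,C>0$ they satisfy $\mathfrak f^N_i(u)\le C(1+|u|)$ on $|u|\le cN^{1/3}$.

Let $\mathfrak h_1,\dots,\mathfrak h_k$ be **independent** processes, with $\mathfrak h_i$ distributed as $\mathfrak h(\mathfrak f_i;1,\cdot)$.

**Theorem 3 (the KPZ regime).** Assume (H) and (K).

(a) For every $\xi\in\mathbb R$, the law of $\tau_{\lfloor x_0N+\xi N^{1/3}\rfloor}\eta_N$ converges to
$$\sum_{i=1}^k\mathbb P\Big(\rho_i\xi+\sigma_i\mathfrak h_i(0)>\max_{l\ne i}\{\rho_l\xi+\sigma_l\mathfrak h_l(0)\}\Big)\,\nu_{\rho_i}.$$

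(b) Under (S), in the sense of finite-dimensional distributions in $u\in\mathbb R$,
$$\frac{X_{N+uN^{2/3}}-x_0N-vuN^{2/3}}{N^{1/3}}\Longrightarrow\frac{\sigma_1\mathfrak h_1\big(-(\lambda-\rho)u/\ell_1\big)-\sigma_2\mathfrak h_2\big((\lambda-\rho)u/\ell_2\big)}{\lambda-\rho}.$$
Moreover, $N^{-1/3}(X_N-x_0N)$ and $\tau_{X_N}\eta_N$ are asymptotically independent.

**Corollary 4.**

(a) Let $0<a<1$, $\eta_0=\mathbf 1_{(-\infty,-at)}+\mathbf 1_{[0,at]}$ and $c_a=a^{-1}\big((1-a^2)/4\big)^{2/3}$. With $P$ as in (1),
$$\lim_{t\to\infty}\operatorname{Law}\big(\tau_{\lfloor c_a\xi t^{1/3}\rfloor}\eta_t\big)=(1-P(\xi))\,\nu_{(1-a)/2}+P(\xi)\,\nu_{(1+a)/2}.$$

(b) Let $0<\rho<\lambda<1$ and $h_0(y)=\min(-\rho y,-\lambda y)+o(|y|^{1/3})$. Let $\chi_1,\chi_2$ be independent Tracy–Widom GOE variables, and put
$$Z=\frac{j(\rho)^{2/3}\chi_1-j(\lambda)^{2/3}\chi_2}{2^{2/3}(\lambda-\rho)}.$$
Then the law of $\tau_{\lfloor vt+\xi t^{1/3}\rfloor}\eta_t$ converges to $\mathbb P(Z>\xi)\nu_\rho+\mathbb P(Z\le\xi)\nu_\lambda$. A second class particle started at $0$ satisfies $t^{-1/3}(X_t-vt)\Rightarrow Z$.

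*Proof.* Apply Theorem 3 with $N=t$. In (a), $x_0=0$, the minimisers are $\pm a$, and each $\mathfrak f_i$ is the narrow wedge. So $\mathfrak h_i(0)$ is GUE distributed. In (b), $x_0=v$, the minimisers are $\pm(\lambda-\rho)$, and $\mathfrak f_i=0$. So $2^{2/3}\mathfrak h_i(0)$ is GOE distributed [MQR]. ∎

Part (a) concerns Nejjar's initial condition with the macroscopic value $M=(1-a)^2t/4$. Since $c_at^{1/3}=a^{-1}((1+a)/2)^{2/3}M^{1/3}$, formula (1) is its formal limit as $a\uparrow1$. We do not treat the intermediate regime $1\ll M\ll t$.

To my knowledge, Theorems 1, 2 and 3(a) are new in this generality even for $q=0$, and Theorem 3(b) is new for $q>0$.

### 1.3 Inputs and method

Theorems 1 and 2 use no integrability. They rely on two results of Liggett ([L1]; see also [L2, Chapter VIII]).

* **(L1)** Every stationary law of ASEP is a mixture of the $\nu_\alpha$, $\alpha\in[0,1]$, and of blocking measures. The latter have left density 0 and right density 1.
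* **(L2)** Every translation invariant stationary law of the basic coupling is concentrated on pairs with $\eta\le\eta'$ or $\eta'\le\eta$.

Theorem 3 also uses the convergence of ASEP to the KPZ fixed point [ACH], stated in Section 6, and standard properties of that limit.

Several ideas are borrowed. The comparison of labels with a blocking measure is from [FKS]. For $q=0$, the second class particle was described through two height functions in [FN2]. Passing from macroscopic to microscopic scales by iteration is in the spirit of [BM, A]. Lemma 4.1 adapts a theorem of Mountford [M], using relative entropy as in [RV]. The use of slow decorrelation [CFP] and localisation at shocks follows [FN1].

The main new step is the uniqueness result, Proposition 4.2. It is proved by coupling the process with its own translate by one site.

## 2. Heights and labels

Unless stated otherwise, $c,C$ are positive constants depending only on $q$.

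Each edge $(x,x+1)$ carries a right Poisson clock of rate $p$ and a left clock of rate $q$. A right ring sorts the two values on the edge increasingly, and a left ring sorts them decreasingly. This rule applies to configurations with values in any ordered set. All processes use the same clocks, whose filtration is $(\mathcal F_t)$.

A jump from $x$ to $x+1$ raises $h(x)$ by one, and the reverse jump lowers it. Let $\Phi_{s,t}h$ be the height at time $t$ when started from $h$ at time $s$, and let $\Phi_t=\Phi_{0,t}$. We use three standard facts.

* **(F1)** Each ring acts monotonically on heights and commutes with adding constants. Hence it is a contraction in the supremum norm.
* **(F2)** There is $V\ge2$ such that the following hold for $T\ge1$, each outside an event of probability $Ce^{-cT}$. First, for all $h$, the value $\Phi_{s,s+T}h(x)$ is unchanged if the height is frozen at all sites at distance at least $VT-1$ from $x$. It then depends only on $h$ and the clocks in $[x-VT,x+VT]$. Second, a tagged particle of any class moves at most $VT$ during $[s,s+T]$.
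* **(F3)** Let $J$ be a finite interval. With probability at least $c_{|J|}>0$, the rings in a given unit time interval on edges touching $J$ are exactly a prescribed sequence of right rings inside $J$ that sorts every configuration on $J$. We then say that $J$ is *sorted*.

For a closed interval $I$, define the *trimming*
$$h^I(x)=\min_{y\in I}\{h(y)+(y-x)^+\}.$$
Endpoints are rounded down for height functions, and the same formula defines $H^I$ for profiles. We have $h^I\ge h$, with equality on $I$. The configuration of $h^I$ is full to the left of $I$ and empty to its right. Also
$$Q_t(H^I)(x)=\min_{y\in I}\{H(y)+tG((x-y)/t)\}.\tag{2}$$

Let $\eta^-_t\le\eta^+_t$ be coupled processes with heights $h_t^\pm$. A *discrepancy* is a site where they differ. The function
$$D_t=h_t^--h_t^+$$
is nondecreasing, and $D_t(x)-D_t(x-1)=1$ exactly at discrepancies. Give a discrepancy at $x$ the *label* $D_t(x)$, and let $Y_t^m$ be the position of label $m$. Labels keep their order and move by nearest-neighbour steps. When label $m$ exists,
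$$Y_t^m\le x\iff D_t(x)\ge m\qquad(x\in\mathbb Z).\tag{3}$$

**Lemma 2.1.** Let $h$ be a height function with configuration $\eta$, and let $z\in\mathbb Z$. Put $h_t^-=\Phi_th^{(-\infty,z]}$ and $h_t^+=\Phi_th^{[z,\infty)}$. For each $t$ there is a random variable $R_t$ with $\mathbb ER_t\le C$ such that
$$0\le\min(h_t^-,h_t^+)-\Phi_th\le R_t\quad\text{on }\mathbb Z.$$
If $\eta(z)=0$, a second class particle started at $z$ is at time $t$ on a discrepancy with label in $[-R_t,R_t]$.

*Proof.* We have $\eta_t^-\le\eta_t\le\eta_t^+$. Initially, the discrepancies with label $m\ge1$ are occupied in $\eta$, and the others are not.

Let $\zeta^\circ(m)$ equal $0,\frac12,1$ for $m<0$, $m=0$, $m>0$ respectively. Let $\Sigma$ be the countable set of finite rearrangements of $\zeta^\circ$. Start a process $\zeta_t$ from $\zeta^\circ$. Whenever a clock rings on an edge occupied by labels $m,m+1$, sort $(\zeta(m),\zeta(m+1))$ accordingly. Then $\eta_t(Y_t^m)=\lfloor\zeta_t(m)\rfloor$. If $\eta(z)=0$, the second class particle is at the label where $\zeta_t=\frac12$.

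Let $\operatorname{inv}(\zeta)$ count the pairs $m<m'$ with $\zeta(m)>\zeta(m')$. Let $r(\zeta)$ be the least $r\ge0$ such that $\zeta=\zeta^\circ$ outside $[-r,r]$. Then $r(\zeta)\le\operatorname{inv}(\zeta)$. Each of $\lfloor\zeta\rfloor$ and $\lceil\zeta\rceil$ is encoded by an integer partition of size at most $\operatorname{inv}(\zeta)$. So at most $e^{C\sqrt n}$ elements of $\Sigma$ have $n$ inversions. Therefore
$$\beta(\zeta)\propto(q/p)^{\operatorname{inv}(\zeta)}$$
defines a probability measure on $\Sigma$ with $\beta(r)<\infty$. For $q=0$ it is the point mass at $\zeta^\circ$.

Let $\zeta_t^*$ follow the same rule as $\zeta_t$, starting from an independent sample of $\beta$. Rings between two discrepancies do not affect $(h^-,h^+)$. In law, they can thus be generated by separate independent clocks attached to the label pairs $(m,m+1)$. Given the trajectory of $(h^-,h^+)$, the process $\zeta^*$ is an exclusion process whose edges are switched on and off on a fixed schedule. Since $\beta$ satisfies detailed balance for each edge separately,
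$$\zeta_t^*\text{ has law }\beta\text{ and is independent of }(h_t^-,h_t^+).\tag{4}$$

Both $\lfloor\zeta^\circ\rfloor$ and $\lceil\zeta^\circ\rceil$ have maximal height among their finite rearrangements. By (F1),
$$r(\zeta_t)\le r(\zeta_t^*)\quad\text{for all }t.\tag{5}$$

Finally, counting the particles of $\eta_t-\eta_t^-$ at sites $\le x$, and those of $\eta_t^+-\eta_t$ at sites $>x$, gives
$$h_t^-(x)-\Phi_th(x)=\sum_{m\le D_t(x)}\lfloor\zeta_t(m)\rfloor,\qquad h_t^+(x)-\Phi_th(x)=\sum_{m>D_t(x)}\big(1-\lfloor\zeta_t(m)\rfloor\big).$$
The first sum is at most $r(\zeta_t)+1$ if $D_t(x)\le0$, and so is the second if $D_t(x)\ge0$. Take $R_t=r(\zeta_t^*)+1$. ∎

Suppose $n$ integer cut points divide $\mathbb R$ into closed intervals $I_0,\dots,I_n$. Applying the lemma $n$ times gives
$$0\le\min_i\Phi_th^{I_i}-\Phi_th\le R\quad\text{on }\mathbb Z,\qquad\mathbb ER\le Cn.\tag{6}$$

## 3. Densities around a random location

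### 3.1 Hydrodynamics with a uniform rate

**Proposition 3.1.** For each $A$ there is $C_A$ such that, for all height functions $h$, all $z$ and all $T\ge1$,
$$\mathbb P\Big(\sup_{|x-z|\le AT}|\Phi_Th(x)-Q_Th(x)|>C_AT^{5/6}\Big)\le C_AT^{-2}.$$

*Proof.* We may assume that $T$ is large. By the Lipschitz property it suffices to treat integer $x$.

*Concentration.* Let $F=\Phi_Th(x)$. Split $[0,T]$ into $\lceil T\rceil$ equal slabs. Define $\tilde F$ by freezing as in (F2) and ignoring, on each edge and in each slab, all rings after the first $\lfloor T^{1/12}\rfloor$. Then $\mathbb P(F\ne\tilde F)\le Ce^{-cT^{1/12}}$.

By (F1), changing the clocks in one slab changes $\tilde F$ by at most $2T^{1/12}$. The bounded differences inequality gives
$$\mathbb P(|\tilde F-\mathbb E\tilde F|>T^{2/3}/2)\le2e^{-cT^{1/6}}.$$
Both $|F-h(x)|$ and $|\tilde F-h(x)|$ are bounded by the number of rings on $(x,x+1)$. By Cauchy–Schwarz,
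$$\mathbb E\big(|F-\mathbb EF|-T^{2/3}\big)^+\le CT^{-10}.\tag{7}$$

*Reduction to step data.* Let $W_y(x)=(y-x)^+$ and $m(z)=\mathbb E\Phi_TW_0(z)$. The slopes of $m$ lie in $[-1,0]$. We claim that
$$\Big|\mathbb E\Phi_Th(x)-\min_{|y-x|\le VT}\{h(y)+m(x-y)\}\Big|\le CT^{2/3}.\tag{8}$$
The upper bound on the expectation follows from $h\le h(y)+W_y$ and (F1).

For the lower bound, choose integers $z_0<\dots<z_n$ spanning $[x-VT,x+VT]\cap\mathbb Z$, with spacing at most $\sqrt T$ and $n\le C\sqrt T$. By (F2), replacing $h$ by $h^{[z_0,z_n]}$ changes the expectation by at most $C$. Also $h^{[z_{i-1},z_i]}\ge h(z_i)+W_{z_i}-\sqrt T$. So (6) yields
$$\mathbb E\Phi_Th(x)\ge\mathbb E\min_i\{h(z_i)+\Phi_TW_{z_i}(x)\}-C\sqrt T.$$
Applying (7) to each term proves (8).

*Identification of $m$.* Average (8) at $x=0$ over data with law $\nu_\rho$ and $h(0)=0$. The mean current is $Tj(\rho)$, and $\mathbb E\max_{|y|\le VT}|h(y)+\rho y|\le C\sqrt T$. Thus
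$$\Big|\min_{|z|\le VT}\{m(z)+\rho z\}-Tj(\rho)\Big|\le CT^{2/3}\qquad(0\le\rho\le1).$$
Optimising over $\rho$ gives $m(z)\ge TG(z/T)-CT^{2/3}$ for $|z|\le VT$. A minimiser $z_\rho$ therefore satisfies
$$m(z_\rho)\le TG(z_\rho/T)+CT^{2/3},\qquad G(z_\rho/T)+\rho z_\rho/T-j(\rho)\le CT^{-1/3}.$$

The convex function $G(u)+\rho u-j(\rho)$ equals $(u-1+2\rho)^2/4$ on $[-1,1]$. Hence, for a large constant $C'$, we have $|z_\rho/T-(1-2\rho)|\le C'T^{-1/6}$ whenever $|1-2\rho|\le1-C'T^{-1/6}$. Every $z\in[-T,T]$ is then within $CT^{5/6}$ of some $z_\rho$, so $m(z)\le TG(z/T)+CT^{5/6}$. This bound extends to $|z|>T$, because the slopes of $m$ lie in $[-1,0]$.

Now (8) gives $|\mathbb E\Phi_Th(x)-Q_Th(x)|\le CT^{5/6}$. Conclude by (7) and a union bound. ∎

In particular, suppose $g$ is $\mathcal F_{s_N}$-measurable with profile $H$, and $(t_N-s_N)/N\to s>0$. Then $\Phi_{s_N,t_N}g$ has profile $Q_sH$. We refer to this as the hydrodynamic limit.

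### 3.2 Descent to microscopic scales

Call $H$ *regular at $x_0$ with density $\rho$* if $H(y)+G(x_0-y)$ has the unique minimiser $y=x_0-(1-2\rho)$ in $[x_0-1,x_0+1]$.

At a point of differentiability, $\partial_xQ_tH(x)=G'((x-y)/t)$ for any minimiser $y$. By compactness, the minimisers in $[x-t,x+t]$ converge to the unique one when the data converge. So if $h_0$ has such a profile $H$, then for every $\varepsilon>0$ there is $\delta_0>0$ such that, for large $N$,
$$|\partial_xQ_th_0(x)+\rho|\le\varepsilon\quad\text{whenever }|t-N|+|x-x_0N|\le\delta_0N\tag{9}$$
and the derivative exists. The same bound holds for $\partial_xQ_1H$ near $x_0$.

**Lemma 3.2.** Let $h_0$ have a profile that is regular at $x_0$ with density $\rho$. Let $h_t=\Phi_th_0$ and $t_N/N\to1$. Let $Y_t$ be either a deterministic site or a tagged discrepancy of a coupled pair, and suppose $Y_{t_N}/N\to x_0$ in probability. Then for all $L\ge1$,
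$$\limsup_{N\to\infty}\mathbb P\Big(\max_{|x|\le L}|h_{t_N}(Y_{t_N}+x)-h_{t_N}(Y_{t_N})+\rho x|>CL^{15/16}\Big)\le CL^{-2}.$$
Consequently, under every limit point of the law of $\tau_{Y_{t_N}}\eta_{t_N}$, both densities equal $\rho$ almost surely.

*Proof.* We may take $L$ large. Put $A=V+2$, $T_n=2^nL$ and $s_n=t_N+L-T_n$. Then $s_0=t_N$ and $s_n-s_{n+1}=T_n$.

For a small $\delta>0$, choose $n_*$ with $\delta N/2<T_{n_*}\le\delta N$. Define
$$a_{n_*}=L^{-1/16},\qquad a_n=a_{n+1}+5T_n^{-1/16}\quad(n<n_*).$$
Then $a_0\le CL^{-1/16}$. Let $E_n$ be the event that, for all real $x<y$ within distance $AT_n$ of $Y_{s_n}$,
$$|h_{s_n}(x)-h_{s_n}(y)-\rho(y-x)|\le a_n(y-x)+2T_n^{7/8}.$$

By (F2), the window of $E_{n_*}$ lies within $(A+V+1)\delta N$ of $x_0N$ with probability tending to one. Use (9) with $\varepsilon=L^{-1/16}$, and Proposition 3.1. They give $\mathbb P(E_{n_*})\to1$ if $\delta$ is small enough.

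Now suppose $E_{n+1}$ holds. Write $T=T_n$, $r=T^{15/16}$ and
$$g(x)=Q_Th_{s_{n+1}}(x)=\min_{|z|\le T}\{h_{s_{n+1}}(x-z)+TG(z/T)\}.$$
For $|x-Y_{s_{n+1}}|\le(2A-2)T$, comparing the minima term by term gives
$$|g(x\pm r)-g(x)\pm\rho r|\le a_{n+1}r+4T^{7/8}.$$
Since $G''\le\frac12$, the function $g(x)-x^2/(4T)$ is concave. At points of differentiability, therefore,
$$\frac{g(x+r)-g(x)}r-\frac r{4T}\le g'(x)\le\frac{g(x)-g(x-r)}r+\frac r{4T}.$$
So $|g'+\rho|\le a_n$ almost everywhere in this window.

By (F2), this window contains the window of $E_n$, except with probability $Ce^{-cT}$. Apply Proposition 3.1 conditionally on $\mathcal F_{s_{n+1}}$. It gives $|h_{s_n}-g|\le T^{7/8}$ on the window, except with probability $CT^{-2}$. Hence $\mathbb P(E_{n+1}\setminus E_n)\le CT_n^{-2}$.

Summing over $n$ gives $\limsup_N\mathbb P(E_0^c)\le CL^{-2}$, which proves the bound. The events in the statement are cylinder events, so the bound passes to limit points. The last claim follows by Borel–Cantelli. ∎

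**Lemma 3.3.** Let $\eta_0^-\le\eta_0^+$ have a discrepancy at $0$, with $h_0^\pm(0)=0$. Suppose their profiles $H^-$ and $H^+$ are regular at $x_0$ with densities $\rho<\lambda$, and $Q_1H^-(x_0)=Q_1H^+(x_0)$. If $t_N/N\to1$, then $Y^0_{t_N}/N\to x_0$ in probability.

*Proof.* By the hydrodynamic limit, $D_{t_N}(Nx)/N\to Q_1H^-(x)-Q_1H^+(x)$. This function vanishes at $x_0$. It is strictly increasing near $x_0$ by the remark after (9). Now use (3). ∎

## 4. The process seen from a discrepancy

Let $\Omega$ be the compact space of ordered pairs with a discrepancy at the origin. Give that discrepancy label $0$ and write $Y_t=Y_t^0$. The *environment*
$$\omega_t=\tau_{Y_t}(\eta_t^-,\eta_t^+)$$
is a Feller process on $\Omega$. When there is only one discrepancy, it is ASEP seen from a second class particle.

**Lemma 4.1.** Let $P_t$ be the semigroup of ASEP or of the environment. If $T_N\to\infty$ and $\mu_NP_{T_N}\to\mu$ weakly, then $\mu$ is stationary.

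*Proof.* By the Feller property, it suffices to prove that
$$\|P_{T+s}\phi-P_T\phi\|_\infty\to0\qquad(T\to\infty)\tag{10}$$
for local $\phi$ and fixed $s>0$. We treat the environment. The same argument applies to ASEP.

Construct the process from clocks attached to the edges of the moving frame. The frame shifts only when one of the two edges at the origin rings. Let $\phi$ depend on $[-r_0,r_0]$, with $r_0\ge1$, and let $u\in[0,T]$ denote time measured backwards from $T$.

Start $r(u)$ at $r_0$. Increase it by one whenever one of the four edges
$$(-1,0),\quad(0,1),\quad(r,r+1),\quad(-r-1,-r)$$
rings. Then $\phi(\omega_T)$ is determined by $\omega_0$ and the rings on edges touching $[-r(u),r(u)]$. The process $r$ increases at rate $4(p+q)$.

Multiply all rates at backward time $u$ by $1+a(u)$, where
$$a(u)=\frac s{(1+u)\log(1+T)}.$$
Since $\int_0^Ta=s$, this replaces $P_T$ by $P_{T+s}$. For large $T$ we have $a\le1$.

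Given $\varepsilon>0$, choose $R$ independent of $T$ so that the event
$$\{r(u)+1\le R+9(p+q)u\text{ for all }u\le T\}$$
has probability at least $1-\varepsilon$ under both sets of rates. This event, and the value of $\phi(\omega_T)$ on it, are determined by $\omega_0$ and the clocks in the cone $|x|\le R+9(p+q)u$. The relative entropy of the two Poisson laws in this cone is at most
$$C_R\int_0^T(1+u)a(u)^2\,du=\frac{C_Rs^2}{\log(1+T)}\longrightarrow0.$$
Pinsker's inequality gives (10). ∎

Fix $0\le\rho<\lambda\le1$. Let $\Omega_{\rho,\lambda}\subset\Omega$ be the set where both densities of $\eta^-$ equal $\rho$ and both densities of $\eta^+$ equal $\lambda$. The dynamics preserves this set.

**Proposition 4.2.** The environment has at most one stationary law concentrated on $\Omega_{\rho,\lambda}$.

*Proof.* By ergodic decomposition, it suffices to show that there is at most one such law that is extremal among stationary laws. Let $\mu$ be one.

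Let $\theta$ recentre a pair at the next discrepancy to the right. It is a bijection of $\Omega_{\rho,\lambda}$ that commutes with the dynamics. Thus $\theta\mu$ is also extremal stationary, and
$$\text{either}\quad\theta\mu=\mu\quad\text{or}\quad\theta\mu\perp\mu.\tag{11}$$
Steps 1–4 exclude the second alternative. Step 5 deduces uniqueness.

**Step 1: speed and gaps.** Start from a fixed $\omega\in\Omega_{\rho,\lambda}$. The profiles $-\rho y$ and $-\lambda y$ satisfy Lemma 3.3 at $x_0=v=1-\rho-\lambda$. So
$$Y_t/t\to v\quad\text{in probability}.\tag{12}$$

Let $\Gamma(\omega)$ be the larger of the distances from the origin to the two neighbouring discrepancies. If $\Gamma>L$, then $(-L,0]$ or $(0,L]$ contains at most one discrepancy. Lemma 3.2, applied to $h^-$ and $h^+$, therefore gives
$$\limsup_{t\to\infty}\mathbb P_\omega(\Gamma(\omega_t)>L)\le CL^{-2}$$
for all $L\ge L_0(\rho,\lambda,q)$. By stationarity and Fatou's lemma, $\mu(\Gamma>L)\le CL^{-2}$. In particular, $\mu(\Gamma)<\infty$.

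**Step 2: coupling with a translate.** Take $\omega_0\sim\mu$, with $h_0^\pm(0)=0$. Run a second pair with the same clocks from
$$\bar h_0^\pm(x)=h_0^\pm(x-1).$$
Let $\bar Y_t$ be the position of its label $0$, and let $\bar\omega_t$ be its environment. By translation invariance, $(\bar\omega_t,\bar Y_t-1)$ has the same law as $(\omega_t,Y_t)$.

By (F1), the differences $B_t^\pm=\bar h_t^\pm-h_t^\pm$ take values in $\{0,1\}$ on $\mathbb Z$. Since
$$\bar D_t=D_t+B_t^--B_t^+,\tag{13}$$
formula (3) gives $Y_t^{-1}\le\bar Y_t\le Y_t^1$. With $\Delta_t=\bar Y_t-Y_t$, we thus have at every time
$$\omega\sim\mu,\qquad\bar\omega\sim\mu,\qquad|\Delta|\le\Gamma(\omega),\qquad\mathbb E\Delta=1.\tag{14}$$

The process $(\omega_t,\tau_{Y_t}B_t^-,\tau_{Y_t}B_t^+)$ is Feller on a compact space. Let $\mathbf m$ be a limit point of its time-averaged laws. Then $\mathbf m$ is stationary. Both $\Delta$ and $\bar\omega$ are functions of the state, continuous wherever $\Gamma<\infty$. Step 1 gives uniform integrability of $\Delta$. Hence (14) also holds under $\mathbf m$.

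**Step 3: under $\mathbf m$, the functions $B^+$ and $B^-$ are almost surely constant.** Consider $B^+$. Call $x$ a *wall* if $B^+(x-1)\ne B^+(x)$, that is, if $\eta^+(x)\ne\bar\eta^+(x)$.

The signs of $\bar\eta^+-\eta^+$ at successive walls alternate. Walls are never created. Two adjacent walls annihilate when either clock between them rings. In the moving frame, set
$$d_x=\mathbf m(x\text{ is a wall}),\qquad e_x=\mathbf m(x\text{ and }x+1\text{ are walls}).$$

For $L\ge2$, the interval $[-L,L]$ can gain a wall only from the sites $\pm(L+1)$, through a jump or a shift of the frame. Stationarity of the number of walls in this interval gives
$$\sum_{-L\le x<L}e_x\le C(d_{-L-1}+d_{L+1}).\tag{15}$$
In particular, $\sum_xe_x<\infty$.

Let $J$ be a finite interval that either contains $0$ or is at distance at least 2 from it. Suppose $J$ contains two walls. It then contains walls of both signs. If $J$ is sorted as in (F3), the two configurations become ordered on $J$, so an annihilation occurs.

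If $0\in J$, the tagged discrepancy stays in $J$ during the sorting. If $0\notin J$, we also require that the edges at the origin do not ring. In both cases the annihilation occurs within distance $|J|$ of $J$ in the moving frame. By stationarity,
$$\mathbf m(J\text{ contains at least two walls})\le C_{|J|}\sum_{\operatorname{dist}(x,J)\le|J|}e_x.\tag{16}$$

Let $J$ have fixed length $n$ and move it to $\pm\infty$. The right side of (16) tends to zero, so $\sum_{x\in J}d_x\le1+o(1)$. Thus $\liminf_L(d_{-L}+d_L)\le2/n$ for every $n$. By (15), all $e_x$ vanish. By (16), there is almost surely at most one wall.

A single wall moves as a second class particle $U_t$ added to $\eta^+\wedge\bar\eta^+$, a configuration of density $\lambda$. Apply Lemma 2.1 to this configuration, cutting at $U_0$, and let $D'_t$ be the resulting height difference. By the hydrodynamic limit and (2),
$$\frac{D'_t(xt)}t\longrightarrow\min_{y\le0}F(y)-\min_{y\ge0}F(y),\qquad F(y)=-\lambda y+G(x-y).$$
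Since $\lambda>0$, the function $F$ is strictly decreasing on $(-\infty,x-(1-2\lambda)]$. So the limit is positive for $x>1-2\lambda$. By Lemma 2.1 and (3), $\mathbb P(U_t\le xt)\to1$ for such $x$.

Because $1-2\lambda<v$, (12) shows that $U_t-Y_t\to-\infty$ in probability. Stationarity now forces $d_x=0$ for every $x$.

The argument for $B^-$ is the same. There $\rho<1$, and a single wall satisfies $\mathbb P(U_t>xt)\to1$ for every $x<1-2\rho$. Since $1-2\rho>v$, it escapes to the right.

**Step 4: $\theta\mu=\mu$.** By Step 3, the two pairs of configurations coincide under $\mathbf m$. By (13), $\bar Y$ is the discrepancy with unbarred label $K=B^+-B^-\in\{-1,0,1\}$. Thus $\bar\omega=\theta^K\omega$.

Since $\mathbb E\Delta=1$, we have $\mathbf m(K=1)>0$. On this event $\bar\omega=\theta\omega$, while $\bar\omega\sim\mu$ and $\theta\omega\sim\theta\mu$. So $\mu$ and $\theta\mu$ are not mutually singular. By (11), they are equal.

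**Step 5: uniqueness.** Let $Y^1(\omega)$ be the first discrepancy to the right of $0$. The ergodic theorem for $\theta$ gives $\mu(Y^1)=1/(\lambda-\rho)$. By $\theta$-invariance,
$$\pi(f)=(\lambda-\rho)\int\sum_{x=0}^{Y^1(\omega)-1}f(\tau_x\omega)\,\mu(d\omega)$$
defines a translation invariant probability measure on ordered pairs. It has densities $\rho,\lambda$ almost surely, and $\pi(f\mathbf 1_\Omega)=(\lambda-\rho)\mu(f)$.

Let $\pi_t$ be its evolution in the fixed frame. Decompose according to the starting site of the discrepancy that is at $0$ at time $t$, and translate that site to the origin. This gives
$$\pi_t(f\mathbf 1_\Omega)=(\lambda-\rho)\sum_x\mathbb E_\mu[f(\omega_t);Y_t=x]=(\lambda-\rho)\mu(f).$$
A translation invariant law with infinitely many discrepancies on both sides is determined by its restriction to $\Omega$. Hence $\pi_t=\pi$.

Let $\mu'$ be another extremal stationary law on $\Omega_{\rho,\lambda}$, with associated measure $\pi'$. Run the four configurations from $\pi\otimes\pi'$ with the same clocks, and take a limit point of the time-averaged laws. This is a stationary, translation invariant coupling of $\pi$ and $\pi'$.

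By (L2), the two upper configurations are almost surely ordered. They have the same density, so the set where they differ has density zero. By translation invariance it is almost surely empty. The same holds for the lower configurations. Thus $\pi=\pi'$ and $\mu=\mu'$. ∎

## 5. Proofs of Theorems 1 and 2

Assume (H). Choose $b_i\in(y_i,y_{i+1})$ for $1\le i<k$, taking $b_1=0$ under (S). Put $b_0=-\infty$, $b_k=\infty$, and
$$h_t=\Phi_th_0,\qquad h_t^i=\Phi_th_0^{[Nb_{i-1},Nb_i]},\qquad H^i=H^{[b_{i-1},b_i]}.$$
Since $H^i\ge H$ with equality at $y_i$, we have $Q_1H^i(x_0)=Q_1H(x_0)$.

Moreover, $H^i$ is regular at $x_0$ with density $\rho_i$. Indeed, any other minimiser would be some $y_l$ with $H^i(y_l)=H(y_l)$. If $l>i$, then $H$ is constant on $[b_i,y_l]$. As $G$ is nonincreasing, $b_i$ would then be a minimiser in (H), which it is not. If $l<i$, then $H$ has slope $-1$ on $[y_l,b_{i-1}]$, and $b_{i-1}$ would be a minimiser because $G'\ge-1$.

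### Proof of Theorem 1

Define
$$d_i=h_N^i(x_N)-h_N(x_N),\qquad g_i=h_N^i(x_N+\cdot)-h_N^i(x_N),\qquad g=h_N(x_N+\cdot)-h_N(x_N).$$
By (6), there is a tight sequence of random variables $R$ with
$$0\le\min_i(d_i+g_i)-g\le R\quad\text{on }\mathbb Z.\tag{17}$$
Pass to a subsequence along which all these objects converge jointly in law, with $d_i\in[0,\infty]$. Then (17) holds in the limit. In particular, $S=\{i:d_i<\infty\}$ is nonempty.

By Lemma 3.2, $g_i(x)/x\to-\rho_i$ as $|x|\to\infty$. So by (17), the configuration of $g$ has left density $\min_{i\in S}\rho_i$ and right density $\max_{i\in S}\rho_i$.

The law of this configuration is stationary by Lemma 4.1. By (L1), its two densities are almost surely either equal or $(0,1)$. The second case is excluded by assumption. Therefore $|S|=1$ almost surely, and (L1) identifies the law as $\sum_i\mathbb P(S=\{i\})\nu_{\rho_i}$.

Let $\iota_N$ be the smallest index minimising $h_N^i(x_N)$. Since the subsequence was arbitrary, we have shown that
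$$\mathbb E\phi(\tau_{x_N}\eta_N)=\sum_i\mathbb P(\iota_N=i)\nu_{\rho_i}(\phi)+o(1).\tag{18}$$

Under (S), we have also shown that $D_N(x_N)=h_N^1(x_N)-h_N^2(x_N)$ tends to infinity in absolute value, in probability. The label of the second class particle is tight by Lemma 2.1. So (3) gives $\mathbb P(X_N\le x_N)=\mathbb P(\iota_N=2)+o(1)$. ∎

### Proof of Theorem 2

Assume (H) and (S). Take $(h^-,h^+)=(h^1,h^2)$, and let $\zeta,\zeta^*$ be as in the proof of Lemma 2.1.

*The environment converges.* Let $t_N/N\to1$. By Lemmas 3.3 and 3.2, every limit point of the law of $\omega_{t_N}$ is concentrated on $\Omega_{\rho,\lambda}$. It is stationary by Lemma 4.1. By Proposition 4.2, $\omega_{t_N}$ converges in law to a measure $\mu$ that depends only on $\rho,\lambda,q$.

*The label processes coalesce.* Let $A_s$ be the event that $\zeta^*$ has not visited $\zeta^\circ$ by time $s$. By (5), $\zeta_s=\zeta_s^*$ outside $A_s$.

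Let $E_s$ be the event that $r(\zeta_s^*)\le R$ and that the labels $-R,\dots,R$ exist and lie in $J=[Y_s-L,Y_s+L]$. Given $\varepsilon>0$, use (4) and the convergence just proved to choose $R$ and then $L$ so that
$$\limsup_N\mathbb P(E_{N-m}^c)\le\varepsilon\quad\text{for every fixed }m.$$

On $E_s$, sorting $J$ brings $\zeta^*$ to $\zeta^\circ$. To see this, give the value $-1$ to holes of $\eta^+$, the value $2$ to particles of $\eta^-$, and the value $\zeta^*(m)$ to label $m$. This configuration evolves by the sorting rule. So the values of $\zeta^*$ in $J$ end up in increasing order, and those outside $J$ do not change.

By (F3), $c_{2L+1}\mathbb P(A_s\cap E_s)\le\mathbb P(A_s\setminus A_{s+1})$. Averaging over $s=N-n,\dots,N-1$ gives
$$\limsup_N\mathbb P(A_N)\le\varepsilon+\frac1{nc_{2L+1}}.$$
Letting $n\to\infty$ and then $\varepsilon\to0$ shows that $\mathbb P(\zeta_N=\zeta_N^*)\to1$. By (4), $(\omega_N,\zeta_N)$ converges in law to $\mu\otimes\beta$, with $\Sigma$ given the discrete topology.

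*The limit.* Define $\Psi(\omega,\zeta)$ by adding to $\eta^-$ the discrepancies with $\zeta=1$ and recentring at the one with $\zeta=\frac12$. Then $\tau_{X_N}\eta_N=\Psi(\omega_N,\zeta_N)$. The map $\Psi$ is continuous at every point of $\Omega_{\rho,\lambda}\times\Sigma$. So $\tau_{X_N}\eta_N$ converges in law to
$$\hat\mu_{\rho,\lambda}:=\Psi_*(\mu\otimes\beta).$$
This law has left density $\rho$ and right density $\lambda$, and it is stationary by Lemma 4.1.

Any fixed configuration with these densities and a second class particle at $0$ satisfies (H) and (S). Indeed, take $H(y)=\min(-\rho y,-\lambda y)$ and $x_0=v$; the minimisers are $\pm(\lambda-\rho)$. So the process converges to $\hat\mu_{\rho,\lambda}$ from every such configuration. Uniqueness follows by dominated convergence. ∎

**Remark 5.1.** Let $T_N\to\infty$, and let $F_N\in\mathcal F_{N-T_N}$ satisfy $\mathbb P(F_N)\to\alpha>0$. Every limit point of the law of $\tau_{X_N}\eta_N$ given $F_N$ is stationary by Lemma 4.1. It is bounded by $\hat\mu_{\rho,\lambda}/\alpha$, so it has densities $\rho,\lambda$. By uniqueness it equals $\hat\mu_{\rho,\lambda}$.

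## 6. Proof of Theorem 3

We use the following theorem of Aggarwal, Corwin and Hegde, written in our normalisation. The case of density $\frac12$ goes back to Quastel and Sarkar [QS].

**Theorem ([ACH, Theorem 2.10]).** Let $\rho\in(0,1)$, $\sigma=j(\rho)^{2/3}$ and $\ell=2j(\rho)^{1/3}$. Let $g=g^N$ be height functions. Suppose that the functions
$$u\mapsto-\frac{g(\ell uN^{2/3})+\rho\ell uN^{2/3}}{\sigma N^{1/3}}$$
converge locally in UC to $\mathfrak f\in\mathrm{UC}$ and are bounded above by a fixed multiple of $1+|u|$. Then for each $s>0$, the process
$$w\mapsto\frac{j(\rho)sN-\rho x-\Phi_{sN}g(x)}{\sigma N^{1/3}},\qquad x=(1-2\rho)sN+\ell wN^{2/3},$$
converges in law to $\mathfrak h(\mathfrak f;s,\cdot)$, locally uniformly.

The time $sN$ may be replaced by any $t_N$ with $t_N/N\to s$, by using $t_N/s$ as the scaling parameter.

This theorem describes the neighbourhood of one characteristic. We must show that different characteristics contribute independently.

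**Lemma 6.1.** Let $g$ be $\mathcal F_{s_N}$-measurable with profile $K$. Let $(t_N-s_N)/N\to s>0$ and $x_N/N\to x$. Suppose that $K(y)+sG((x-y)/s)$ has a unique minimiser over $\mathbb R$, lying in the interior of a compact interval $I$. Then the sequence
$$\Phi_{s_N,t_N}g^{NI}(x_N)-\Phi_{s_N,t_N}g(x_N)$$
is tight.

*Proof.* Apply (6) conditionally on $\mathcal F_{s_N}$, cutting at the endpoints of $NI$. The minima (2) over the two outer half-lines are attained, and they are strictly larger than the minimum over $I$. By the hydrodynamic limit, the middle piece is the smallest of the three with probability tending to one. ∎

Assume (H) and (K), and put
$$A_i(t,x)=\frac{L_i(t,x)-h_t^i(x)}{\sigma_iN^{1/3}}.$$

**Proposition 6.2.** Consider finitely many sequences $(t_N,x_N)$, each satisfying $t_N/N\to1$ and
$$\frac{x_N-Ny_i-v_it_N}{\ell_iN^{2/3}}\to w_i\in\mathbb R\qquad(1\le i\le k).$$
Then $A_i(t_N,x_N)\Rightarrow\mathfrak h_i(w_i)$, jointly over $i$ and over these sequences.

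*Proof.* Under (K), we have $|v_i|<1$. So $y_i$ is the unique minimiser of $H^i(y)+G(x_0-y)$ over all of $\mathbb R$. By Lemma 6.1, we may replace $h_0^i$ by the trimming of $h_0$ to $N[y_i-\varepsilon,y_i+\varepsilon]$, for a small fixed $\varepsilon$. We keep the notation $h^i,H^i,A_i$. The minimiser $y_i$ remains unique.

The rescaled initial condition of $h^i$ equals $\mathfrak f_i^N$ on the trimming interval and decreases away from it. By (K), the theorem of [ACH] applies to $h^i$.

Fix $s\in(0,1)$, and set $x_N'=\lfloor x_N-v_i(t_N-sN)\rfloor$, which depends on $i$. Then
$$A_i(t_N,x_N)\Rightarrow\mathfrak h(\mathfrak f_i;1,w_i),\qquad A_i(sN,x_N')\Rightarrow\mathfrak h(\mathfrak f_i;s,w_i).\tag{19}$$
For fixed $i$, the second convergence holds jointly over the given sequences.

**Step 1: slow decorrelation.** We claim that, for every $\kappa>0$,
$$\lim_{s\uparrow1}\limsup_N\mathbb P\big(|A_i(t_N,x_N)-A_i(sN,x_N')|>\kappa\big)=0.\tag{20}$$
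By (F1),
$$h^i_{t_N}(x_N)\le h^i_{sN}(x_N')+\Phi_{sN,t_N}W_{x_N'}(x_N).$$
Also $L_i(t_N,x_N)-L_i(sN,x_N')=(t_N-sN)G(v_i)+O(1)$. The theorem of [ACH] for step data therefore gives
$$A_i(t_N,x_N)\ge A_i(sN,x_N')+(1-s)^{1/3}\chi_N,$$
where, for each $s$, $\chi_N$ converges in law to a GUE variable.

Suppose (20) fails. Choose $s_m\uparrow1$ and $N_m$ along which the probability in (20) stays bounded below. Take $N_m$ so large that the laws of the three variables above are within $1/m$ of their limits in the Prokhorov metric.

The KPZ fixed point is continuous at positive times. So any joint limit $(U,U')$ of the two variables in (19) along this sequence has equal marginals. It also satisfies $U\ge U'$. Hence $U=U'$ almost surely, a contradiction.

**Step 2: independence at time $sN$.** Fix $i$ and let $\gamma(u)=y_i+v_iu$ be its characteristic. Take an integer $n$, and put
$$\delta=s/n,\qquad I_m=[\gamma(m\delta)-\delta,\gamma(m\delta)+\delta].$$
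Let $g^0=h^i$. For $0\le m<n$, obtain the process $g^{m+1}$ from $g^m$ by trimming it to $NI_m$ at time $m\delta N$ and continuing with the same clocks.

Let $K_m$ be the profile of $g^m$ at time $m\delta N$. By the hydrodynamic limit, $K_0=H^i$ and $K_{m+1}=Q_\delta(K_m^{I_m})$. Induction gives
$$K_m\ge Q_{m\delta}H^i,\qquad K_m(\gamma(m\delta))\le H(y_i)+m\delta G(v_i),\tag{21}$$
where $Q_0$ is the identity.

Let $u=m\delta<s$. We claim that $\gamma(u)$ is the unique minimiser of
$$K_m(y)+(s-u)G\Big(\frac{\gamma(s)-y}{s-u}\Big).$$
Let $y$ be a minimiser, and let $y'$ attain the minimum defining $Q_uH^i(y)$, with $y'=y$ if $u=0$. Let $\psi$ be the polygonal path through $(0,y')$, $(u,y)$, $(s,\gamma(s))$ and $(1,x_0)$. By Jensen's inequality and (21),
$$H^i(y')+G(x_0-y')\le H^i(y')+\int_0^1G(\psi')\le H(y_i)+G(v_i).$$
So $y'=y_i$, and equality holds in Jensen's inequality. Since $G$ is strictly convex near $v_i$, we get $\psi=\gamma$. This proves the claim.

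By Lemma 6.1, each difference $g^{m+1}_{sN}(x_N')-g^m_{sN}(x_N')$ is tight. Hence $g^n_{sN}(x_N')-h^i_{sN}(x_N')$ is tight.

Each trimming retains only the heights on $NI_m$. Apply (F2) in each of the $n$ time intervals. With probability tending to one, the restriction of $g^n_{sN}$ to $NI_n$ then equals a fixed function of the clocks in the tube
$$\{(t,x):0\le t\le sN,\ |x-N\gamma(t/N)|\le(V+3)\delta N\}.$$
For large $N$, the point $x_N'$ lies in $NI_n$.

Up to time $s$, the characteristics with indices $i\ne l$ are at distance at least $(1-s)|y_i-y_l|$. For large $n$ the $k$ tubes are therefore disjoint, and their clocks are independent.

It follows that the variables $A_i(sN,x_N')$ converge jointly, with limits that are independent for different $i$. Let $s\uparrow1$, and use (20) and the continuity of the KPZ fixed point. ∎

*Proof of Theorem 3.* We first note that $\mathfrak h_i(w)$ has no atoms. The process $\mathcal L(\cdot,0;w,1)$ is a parabolic Airy$_2$ process. By the Brownian Gibbs property [CH], its law on a compact interval is absolutely continuous with respect to that of a Brownian motion plus an independent Gaussian constant. So the supremum of $\mathfrak f_i+\mathcal L(\cdot,0;w,1)$ over $[-n,n]$ has no finite atoms. Almost surely, this supremum equals $\mathfrak h_i(w)$ for some $n$.

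(a) Let $x_N=\lfloor x_0N+\xi N^{1/3}\rfloor$. Since $j(\rho_i)-\rho_iv_i=G(v_i)$,
$$h_N^i(x_N)=NQ_1H(x_0)-N^{1/3}\big(\rho_i\xi+\sigma_iA_i(N,x_N)\big)+O(1).$$
Apply Proposition 6.2 with all $w_i=0$. Ties have probability zero in the limit, so $\mathbb P(\iota_N=i)$ converges to the stated weight. Now use (18).

(b) Let $t_N=N+uN^{2/3}$ and $x_N=\lfloor x_0N+vuN^{2/3}+\xi N^{1/3}\rfloor$. Then $w_i=(v-v_i)u/\ell_i$, where $v-v_1=-(\lambda-\rho)$ and $v-v_2=\lambda-\rho$.

Since $j(\lambda)-j(\rho)=v(\lambda-\rho)$, we have
$$L_1(t,x)-L_2(t,x)=(\lambda-\rho)\big(x-x_0N-v(t-N)\big).$$
Therefore
$$N^{-1/3}D_{t_N}(x_N)=(\lambda-\rho)\xi-\sigma_1A_1(t_N,x_N)+\sigma_2A_2(t_N,x_N)+o(1).$$
By (3), $X_{t_N}\le x_N$ exactly when $D_{t_N}(x_N)$ is at least the label of the second class particle. That label is tight by Lemma 2.1. Proposition 6.2, applied to finitely many pairs $(u,\xi)$, now gives convergence of the joint distribution functions.

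Finally, $N^{-1/3}(X_N-X_{N-N^{1/4}})\to0$ in probability. Asymptotic independence follows from Remark 5.1, applied to the events $\{X_{N-N^{1/4}}\le x_0N+\xi N^{1/3}\}$. ∎
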